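\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\fl}{\mathbb{F}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\kb}{\bar\kappa}
\newcommand{\bPsi}{\boldsymbol{\Psi}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}

\title[Non-vanishing for cubic and quartic function fields]{Non-vanishing at the central point for almost all cubic and quartic function fields}
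\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dedekind zeta function is non-zero at the central point for $100\%$ of the non-Galois cubic extensions of $\fq(T)$, ordered by the product of their ramified primes. This holds for every fixed odd $q\equiv1\pmod 3$. In the ordering by discriminant, Ahlquist recently obtained the proportion $75\%$.

We also obtain $100\%$ non-vanishing for $S_4$-quartic extensions, for every fixed $q\equiv 1\pmod 8$ coprime to $3$, when a field is weighed by the product of its discriminant and that of its cubic resolvent. These are non-abelian counterparts of the theorem of Koymans, Pagano and Shusterman on Chowla's conjecture. The proof is a version of Smith's method which is uniform in the resolvent field, and in which the higher pairings are controlled by commutators and a counting argument.
\end{abstract}

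\maketitle

\section{Introduction}
Let $q$ be a fixed prime power coprime to $6$, and write $F=\fq(T)$. For $X=q^n$, let
\[
\mathcal F_3(X):=\Big\{K:\ [K:F]=3,\ K/F\text{ non-Galois},\ \prod_{P\mid \Disc(K)}|P|\le X\Big\},
\]
with fields taken up to isomorphism. We ask how often the Dedekind zeta function $\zeta_K(s)$ vanishes at $s=1/2$. The Katz--Sarnak philosophy predicts that this happens with density zero in any natural ordering. This is the cubic counterpart of the statistical form of Chowla's conjecture.

For quadratic fields, Soundararajan \cite{Sound} proved non-vanishing in $87.5\%$ of cases over $\mathbb Q$, and Bui--Florea \cite{BF} reached $94.27\%$ over $F$. Ellenberg--Li--Shusterman \cite{ELS} obtained a proportion tending to $1$ as the constant field grows. Recently, Koymans--Pagano--Shusterman \cite{KPS} obtained $100\%$ for imaginary quadratic fields and every fixed $q\equiv 1\pmod 8$. Shen \cite{Shen} extended this to all global function fields of odd characteristic.

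Less is known for non-Galois fields. Shankar--S\"odergren--Templier \cite{SST} showed that $\zeta_K(1/2)\ne0$ for infinitely many non-Galois cubic number fields. Ahlquist \cite{Ahl} then obtained the proportion $75\%$ for cubic fields ordered by discriminant, under the GRH over $\mathbb Q$ and unconditionally over $F$. His proof computes the one-level density for Fourier support in $(-1,1)$, and that route gives $100\%$ only if the support can be taken arbitrarily large.

Our first result gives the predicted density in the family $\mathcal F_3(X)$.

\begin{theorem}\label{cubic}
Suppose that $q\equiv1\pmod 3$. Then, as $X\to\infty$,
\[
\frac{\#\{K\in\mathcal F_3(X):\zeta_K(1/2)=0\}}{\#\mathcal F_3(X)}\ll_q\frac1{(\log\log X)^{1/7}}.
\]
\end{theorem}

Ordering by the product of the ramified primes was advocated by Wood \cite{Wood}, and cubic number fields were counted in this ordering by Shankar--Thorne \cite{ST}. It can also be described through resolvents. For $d=3,4$, an $S_d$-field $K$ of degree $d$ has a resolvent field $R$ of degree $d-1$, and $\Disc(K)=\Disc(R)f_K^2$ with $f_K$ squarefree. We put
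\[
\mathrm{Ht}(K):=|\Disc(K)\Disc(R)|^{1/2}=|\Disc(R)|\,|f_K|.
\]
For $d=3$, this is the product of the norms of the ramified primes. Let $\mathcal F_4(X)$ be the set of $S_4$-quartic extensions of $F$ with $\mathrm{Ht}(K)\le X$.

\begin{theorem}\label{quartic}
Suppose that $q\equiv1\pmod 8$. Then, as $X\to\infty$,
\[
\frac{\#\{K\in\mathcal F_4(X):\zeta_K(1/2)=0\}}{\#\mathcal F_4(X)}\ll_q\frac1{(\log\log X)^{1/7}}.
\]
\end{theorem}

\begin{remark}
Neither theorem requires $q$ to be large, and both cover all square $q$ coprime to $6$. The ordering, however, is essential to our proof. We do not improve the proportion $75\%$ in the ordering by discriminant.
\end{remark}

\subsection{Fields with a given resolvent}
Both theorems follow from a result for a single resolvent. Put $\ell=3$ if $d=3$, and $\ell=2$ if $d=4$. The congruence conditions above say exactly that $q$ is a square in $\mathbb Z_\ell$, and we assume this from now on.

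Let $R'=R$, unless $d=3$ and $q$ is the square of a positive integer congruent to $2$ modulo $3$, in which case we let $R'=R\mathbb F_{q^2}$. Write $h(R)=\dim_{\fl}\Pic(R')/\ell$. A prime is \emph{simply ramified} in a field if it divides the discriminant exactly once.

\begin{theorem}\label{fibre}
Let $R/F$ be an extension of degree $d-1$ with a simply ramified prime, and suppose that
\[
\deg\Disc(R)\le N^{3/2},\qquad h(R)\le(\log N)^{1/42}.
\]
Among the $S_d$-fields $K$ with resolvent $R$ and $\deg f_K\le N$, the proportion which have a simply ramified prime and satisfy $\zeta_K(1/2)=0$ is $O_q\big((\log N)^{-1/7}\big)$.
\end{theorem}

When $d=3$, all of these fields have a simply ramified prime.

\subsection{Proof overview}
We have $\zeta_K(s)/\zeta_F(s)=L(s,\omega^\psi)$ for a character $\omega^\psi$ of order $\ell$ over $R$. Only the characters with trivial corestriction to $F$ occur. They form a set of about square-root size, so density results for all characters of $R$ say nothing about them. Moreover, the places at which they ramify cannot be varied independently of their conjugates, and the genus of $R$ is typically comparable to $N$.

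Our framework is Smith's method \cite{Smith1,Smith2}, which was brought to central values in \cite{KPS}. A central zero produces cocycles modulo every power of a prime above $\ell$. Their reductions lie in a decreasing sequence of spaces $V_k$, and a pairing obstructs passing from $V_k$ to $V_{k+1}$. One shows that this pairing oscillates as the ramified primes vary over a product set. We also use Shen's observation \cite{Shen} that a central zero has even order, so that only off-diagonal values of the pairing are needed. The first-moment estimate in Section \ref{first} and the choice of primes in \eqref{switch} are analogues of steps in his paper.

We depart from these works in the proof of oscillation, given in Section \ref{higher}. We let $k+1$ primes range over a grid of side $B$, and choose one further prime $y$ last. To each grid point we attach an iterated commutator, as in the theory of arithmetic Milnor invariants \cite{Mor}. Multiplying the Frobenius of $y$ by this commutator changes the pairing at that point only. The pairing also depends on symbols which we cannot control, such as those between $y$ and its own conjugates. However, these carry at most $B^{k+1/2}$ digits of information, whereas there are $B^{k+1}$ commutators. We finish with Hoeffding's inequality and a union bound, a device also found in \cite{Smith2}. No reflection principle or large sieve is needed.

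\subsection{Prospects for improvement}
The method needs $f_K$ to have many prime factors. In the ordering by discriminant, $f_K$ is typically bounded, so that ordering seems to require a different idea. For $q\equiv2\pmod3$, one would need to bound on average the eigenspaces for $\pm\sqrt{-1}$ of Frobenius on the $3$-torsion of hyperelliptic Jacobians. Counts of cubic extensions of $F$ do not provide such a bound.

\subsection{Conventions}
Primes of $F$ include the prime at infinity, and $|P|=q^{\deg P}$. The absolute Galois group of a field $L$ is $G_L$. A \emph{character} has values in $\fl$ unless we say otherwise, and all cocycles are continuous. Implied constants, and the small constants $c>0$, depend at most on $q$. We write $\PP$ and $\EE$ for probability and expectation.

\section{Preliminaries}
\subsection{Resolvents}
We have $S_d=A\rtimes S_{d-1}$, where $A\subset\fl^{d-1}$ consists of the vectors with sum zero. The module $A$ is irreducible and self-dual, and $\fl^{d-1}=\fl\oplus A$. Let $R/F$ be an $S_{d-1}$-field of degree $d-1$. It makes $A$ a $G_F$-module, and Shapiro's lemma identifies $H^1(F,A)$ with a direct summand of $\Hom(G_R,\fl)$.

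A non-zero $\psi\in H^1(F,A)$ defines an affine action of $G_F$ on $A$, and hence an $S_d$-field $K_\psi$ with resolvent $R$. Each such field arises from exactly $\ell-1$ classes. Let $\omega$ be a primitive $\ell$th root of unity. The standard representation of $S_d$ is induced from $\omega^\psi$, so that
\[
\zeta_{K_\psi}(s)=\zeta_F(s)L(s,\omega^\psi),\qquad \Disc(K_\psi)=\Disc(R)f_\psi^2,
\]
where $f_\psi$ is the product of the primes of $F$ at which $\psi$ ramifies. We write $\mathcal H_R(N)$ for the set of $\psi$ with $\deg f_\psi\le N$, and $\cU_R$ for the group of everywhere unramified $\psi$.

If $q$ is a square in $\mathbb Z$, let $\sqrt q$ be the positive root. Otherwise, let it be a root in $\mathbb Z_\ell$ which is $1$ modulo $\ell$. Let $\kappa:G_F\to\mathbb Z_\ell^\times$ factor through the Galois group of the constant field and send the $q$th power map to $\sqrt q$. Its reduction $\kb$ modulo $\ell$ has order at most $2$ and cuts out $R'/R$.

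\subsection{Marked primes}
From here until Section \ref{sumsect}, except in Lemma \ref{count}, we assume that $R$ and $N$ are as in Theorem \ref{fibre}, with $N$ large. We set
\[
\lambda=\log N,\qquad t=\lambda^{1/42},\qquad k_0=\lfloor\lambda^{1/6}\rfloor,\qquad B=\lceil\exp(\lambda^{1/5})\rceil,\qquad D=\exp(\lambda^{1/2}).
\]
Let $E$ be the Galois closure of $R'/F$, and let $\Delta=\Gal(E/F)$. Thus $E=R'$ if $d=3$, while $R'=R$ and $\Delta=S_3$ if $d=4$. As $R$ has a simply ramified prime, there is a $\sigma\in G_F$ which fixes all constants and maps to a $(d-1)$-cycle. Let $H$ be the Galois closure over $F$ of the class field of $\Pic(R')/\ell$. Then $H/E$ is unramified and elementary abelian of degree $e^{O(t)}$, and it contains the constant extension of $E$ of degree $\ell$.

A prime of $F$ is \emph{split} if it splits completely in $E$. A \emph{marked prime} is a place of $E$ above a split prime. A \emph{packet} of degree $j$ is a non-empty set consisting of all marked primes of norm $q^j$ with a given Frobenius in $\Gal(H/E)$.

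\begin{lemma}\label{cheb}
Let $\Omega/E$ be a Galois $\ell$-extension containing $H$, with $\log[\Omega:F]\le D^{1/2}$. Suppose that the primes of $F$ ramifying in $\Omega$ have total degree at most $N^2$. Let $\Gamma$ be the subgroup of $\Gal(\Omega/H)$ fixing the constants, and let $\cX$ be a packet of degree $j\in[D/2,N]$ whose members are unramified in $\Omega$.

Then $\#\cX\ge q^{j/2}$, and the Frobenius elements of $\cX$ lie in one coset $C$ of $\Gamma$. If $C'\subset C$ is invariant under conjugation by $\Gal(\Omega/E)$, then the proportion of $\cX$ with Frobenius in $C'$ is $(1+O(1/N))\#C'/\#C$.
\end{lemma}
\begin{proof}
We use the Chebotarev theorem \cite[Proposition 6.4.8]{FJ}. If a conjugacy class $C'$ acts on the constants as the $q^j$th power map, then the number of places of $E$ of norm $q^j$ with Frobenius in $C'$ is
\[
c_\Omega\,\#C'\,q^j/j+O\big([\Omega:F]^2(g_\Omega+1)q^{j/2}\big).
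\]
Here $g_\Omega$ is the genus, and $c_\Omega\ge[\Omega:E]^{-1}$ does not depend on $C'$. Since $\Omega/F$ is tame, $g_\Omega\le[\Omega:F]N^2$. Only $O(q^{j/2}+N^2)$ of these places fail to be marked primes. The claims follow, as $q^{D/4}$ exceeds every fixed power of $N[\Omega:F]$.
\end{proof}

If $\Omega/E$ is elementary abelian, then $\Gamma=\Gal(\Omega/H)$. Hence the Frobenius values of characters of $G_E$ are jointly equidistributed on a packet as soon as the characters are linearly independent on $G_H$.

\subsection{Reciprocity}
Note that $\mu_\ell\subset F$ and that $-1$ is an $\ell$th power in $F$. We fix an isomorphism $\mu_\ell\simeq\fl$. At a place $\gP$, we write $\phi_\gP$ for a Frobenius element. We write $\tau_\gP$ for an element of the corresponding inertia group on which the Kummer character of any $u$ takes the value $\mathrm{ord}_\gP(u)$. Conjugation by $G_F$ preserves this normalisation. For characters $a,b$ of $G_{R'}$, Hilbert reciprocity reads
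\begin{equation}\label{recip}
\sum_\gP(a,b)_\gP=0,\qquad (a,b)_\gP:=a(\phi_\gP)b(\tau_\gP)-a(\tau_\gP)b(\phi_\gP).
\end{equation}

The extension $E/R'$ is either trivial or ramified quadratic. By the Chebotarev theorem, $\Pic(R')/\ell$ therefore has a basis of places lying above split primes of degree less than $D$. Let $S_0$ be the set of these primes, so that $\#S_0\le t$.

For a place $\gP$ of $R'$ not above $S_0$, Kummer theory gives a character $\eta_\gP$ of $G_{R'}$ which has $\eta_\gP(\tau_\gP)=1$ and is unramified away from $\gP$ and the basis places. Its ramification at the basis places depends only on the class of $\gP$ in $\Pic(R')/\ell$. By adding an unramified character, we make it vanish on a fixed Frobenius element at each basis place. Then \eqref{recip} gives
\begin{equation}\label{symm}
\eta_\gP(\phi_{\gP'})=\eta_{\gP'}(\phi_\gP)\qquad(\gP\ne\gP').
\end{equation}

For a marked prime $x$ above $P$ and $0\le e\le d-2$, put $\phi_{x,e}=\sigma^e\phi_x\sigma^{-e}$ and $\tau_{x,e}=\sigma^e\tau_x\sigma^{-e}$. These pairs belong to the $d-1$ places of $R$ above $P$. Let $\gP_0,\gP_1$ be the places of $R'$ corresponding to $e=0,1$. Corestrict $\eta_{\gP_0}-\eta_{\gP_1}$ to $R$, project it to $H^1(F,A)$, and call the result $\psi_x$. It is unramified outside $S_0\cup\{P\}$, and
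\begin{equation}\label{marking}
\big(\psi_x(\tau_{x,e})\big)_e=\begin{cases}(1,-1),&d=3,\\(1,-1,0),&d=4.\end{cases}
\end{equation}
Its ramification above $S_0$ depends only on the packet containing $x$.

\section{Counting fields with a given resolvent}
Let $\theta(P)=\#H^0(F_P,A)-1$, extended multiplicatively to squarefree $f$, and let $Z_R(N)=\sum_{\deg f\le N}\theta(f)$.

\begin{lemma}\label{count}
Let $R$ be any $S_{d-1}$-field, and put $m=\deg\Disc(R)$.
\begin{enumerate}
\item[(i)] At most $\#\cU_R\,\theta(f)$ classes have $f_\psi=f$. Moreover, $Z_R(N)\ll q^N(\log(m+16))^{O(1)}$ for all $N\ge0$.
\item[(ii)] If $R$ has a simply ramified prime, $N$ is large and $m\le N^{3/2}$, then
\[
\#\mathcal H_R(N)=Z_R(N)+O(\#\cU_R\,q^{4N/5}),\qquad Z_R(N)\gg q^N(\log N)^{-O(1)}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Global duality gives an exact sequence
\[
0\to\cU_R\to H^1(F,A)\to\bigoplus_PH^1(F_P,A)/H^1_{\rm ur}(F_P,A)\to\cU_R^\vee.
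\]
The summand at $P$ is dual to $H^1_{\rm ur}(F_P,A)$ and has order $\theta(P)+1$. This proves the first claim. By orthogonality, we also obtain the following analogue of the formulae of Cohen--Thorne \cite{CT1,CT2}:
\begin{equation}\label{poisson}
\#\{\psi:f_\psi=f\}=\sum_{b\in\cU_R}\prod_{P\mid f}\theta_b(P).
\end{equation}
Here $\theta_b(P)=\theta(P)$ if $b$ is trivial at $P$, and $\theta_b(P)=-1$ otherwise.

For $P\nmid\Disc(R)$, the number $\theta(P)$ counts the places of $R$ above $P$ of residue degree one. Unless $R$ is a constant extension, Weil's theorem gives $\sum_{\deg P=j}\theta(P)=q^j/j+O(mq^{j/2})$. In all cases, it follows that
\begin{equation}\label{mertens}
\sum_{\deg P\le N}\frac{\theta(P)}{|P|}=\log(N+1)+O(\log\log(m+16)).
\end{equation}
Let $g$ be multiplicative and supported on squarefree $f$, with $0\le g(P)\le9$. Writing $\deg f=\sum_{P\mid f}\deg P$ and summing over $P$ first yields the standard bound
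\begin{equation}\label{hr}
\sum_{\deg f\le N}g(f)\ll\frac{q^N}{N+1}\exp\Big(\sum_{\deg P\le N}\frac{g(P)}{|P|}\Big).
\end{equation}
This proves (i).

For the lower bound in (ii), consider $f=f'P$ of degree $N$ with $\deg f'\le N/3$. These contribute
\[
\gg\frac{q^N}N\sum_{\deg f'\le N/3}\frac{\theta(f')}{|f'|}\ge\frac{q^N}{2N}\prod_{\deg P\le cN}\Big(1+\frac{\theta(P)}{|P|}\Big),
\]
by Markov's inequality applied to $\deg f'$ in the expanded product. Now use \eqref{mertens}.

Finally, let $b\ne0$. For $P\nmid\Disc(R)$, the number $\theta_b(P)+1$ counts the places of $K_b$ above $P$ of residue degree one. Hence $\sum_{\deg P=j}\theta_b(P)\ll\min(q^j,mq^{j/2})$, and so $\prod_P(1+\theta_b(P)u^{\deg P})\ll e^{O(\sqrt m)}$ on $|u|=q^{-3/4}$. By Cauchy's estimate, each such $b$ contributes $O(q^{4N/5})$ when \eqref{poisson} is summed over $f$.
\end{proof}

\subsection{Cells}
Choose $\psi\in\mathcal H_R(N)$ uniformly at random. Its \emph{free primes} $P_1,\dots,P_r$ are the split primes of degree at least $D$ which divide $f_\psi$, listed by increasing degree. By Lemma \ref{count}, two of them have the same degree with probability
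\[
\ll e^{O(t)}q^{-N}\sum_{j\ge D}(q^j/j)^2q^{N-2j}\ll e^{-t},
\]
and we discard this event. Above each $P_i$, there are exactly $\#\Delta/(d-1)$ marked primes $x_i$ for which $(\psi(\tau_{x_i,e}))_e$ is the vector in \eqref{marking}. We choose one at random, let $\cX_i$ be its packet, and write
\begin{equation}\label{cell}
\psi=\psi_0+\psi_{x_1}+\dots+\psi_{x_r}.
\end{equation}
Now keep $\psi_0$ fixed and let $x=(x_i)$ range over $\prod_i\cX_i$. This changes neither $\deg f_\psi$ nor the ramification away from the free primes. Our probability space is thus partitioned into such products, which we call \emph{cells}, and the measure is uniform on each of them.

To a point of a cell we attach a set $\cQ$ of places of $R'$. For $d=3$, it contains one place above each split prime $P\mid f_\psi$ outside $S_0$, namely $x_i$ if $P=P_i$. For $d=4$, it contains all places ramified in $\psi$ which lie above neither $S_0$ nor $\Disc(R)$. We write $\cQ=\cQ_{\rm free}\sqcup\cQ_{\rm fix}$, where $\cQ_{\rm free}$ consists of the places above free primes. It is indexed by the pairs $(i,e)$ with $0\le e\le d-3$, and we take $\cQ_{\rm fix}$ to be the same throughout the cell.

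We call a cell \emph{regular} if the following conditions hold.
\begin{enumerate}
\item[(a)] We have $r\asymp\lambda$ and $\#\cQ_{\rm fix}\le\frac34\#\cQ_{\rm free}$.
\item[(b)] Only $O(t)$ primes divide both $f_\psi$ and $\Disc(R)$.
\item[(c)] If $a\in H^1(R,\fl(\kb))$ vanishes on $G_H$ but not on $G_E$, then $a(\phi_{x_i,e})\ne0$ for some $i$ and some $e\in\{0,1\}$.
\end{enumerate}

\begin{lemma}\label{regular}
With suitable constants in (a) and (b), the regular cells have total probability $1-O(e^{-t})$.
\end{lemma}
\begin{proof}
For a set $\mathcal P$ of primes of degree at most $N$, let $v$ be the number of its members dividing $f_\psi$, and let $\mu=\sum_{P\in\mathcal P}\theta(P)/|P|$. Lemma \ref{count}, \eqref{mertens} and \eqref{hr} give
\[
\EE z^v\ll e^{O(t)}e^{(z-1)\mu}\qquad(0<z\le3).
\]
For the primes dividing $\Disc(R)$, we have $\mu\ll\log\lambda$, and the choice $z=3$ gives (b). Taking $z$ close to $1$ shows that, for each fixed $\epsilon>0$, we have $|v-\mu|\le\epsilon\lambda$ outside an event of probability $O(N^{-c(\epsilon)})$.

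By Chebotarev, the split primes of degree at least $D$ have $\mu=((d-1)/\#\Delta+o(1))\lambda$, while the primes of degree less than $D$ have $\mu=o(\lambda)$. This gives (a) for $d=3$. For $d=4$, the primes with Frobenius a transposition have $\mu=(1/2+o(1))\lambda$, and each one dividing $f_\psi$ contributes one place to $\cQ_{\rm fix}$. Inert primes never divide $f_\psi$. As $\#\cQ_{\rm free}=2r$ is close to $\lambda$, we again obtain (a).

In (c) there are $e^{O(t)}$ classes $a$. For each, the image of $g\mapsto(a(\sigma^eg\sigma^{-e}))_e$ on $G_E$ is a non-zero $S_{d-1}$-submodule of $\fl^{d-1}$. It therefore contains a vector with at least two non-zero coordinates. The split primes of degree at least $D$ whose Frobenius gives such a vector have $\mu\gg\lambda$. One of them divides $f_\psi$ with probability $1-O(N^{-c})$, and then (c) holds for $a$, whichever marking is chosen.
\end{proof}

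\section{Central zeros and Selmer cocycles}
Fix $\psi\neq0$. Let $\cO=\mathbb Z_\ell[\omega]$ and $\pi=\omega-1$, so that $\cO/\pi=\fl$. Let $S$ consist of the places of $R$ which lie above $S_0$ or ramify in $\psi$, and let $G_S$ be the Galois group of the maximal extension of $R$ unramified outside $S$. Put
\[
\Psi=\kappa\,\omega^\psi:G_S\to\cO^\times.
\]
A \emph{cocycle modulo $\pi^j$} is a map $a:G_S\to\cO/\pi^j$ with $a(gg')=a(g)+\Psi(g)a(g')$. The cocycles modulo $\pi$ form the space $Z^1(G_S,\fl(\kb))$, and they restrict to characters of $G_{R'}$. Let $\psi^\sharp$ be the reduction of $(\Psi-1)/\pi$ on $G_{R'}$. It differs from $\psi$ by an unramified character.

\subsection{Local conditions}
A place $\gp$ of $R$ is \emph{active} if $\kb$ is trivial on its decomposition group. At an inactive place, all local cohomology of $\fl(\kb)$ vanishes, by local duality and the Euler characteristic formula. At an active $\gp\in S$, we write $\phi=\phi_\gp$ and $\tau=\tau_\gp$, and define
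\[
\rho_\gp(a)=\begin{cases}a(\phi)-\dfrac{\Psi(\phi)-1}{\Psi(\tau)-1}\,a(\tau),&\psi(\tau)\ne0,\\[2mm] a(\tau),&\psi(\tau)=0,\end{cases}
\qquad
\beta_\gp(b)=\begin{cases}b(\tau),&\psi(\tau)\ne0,\\-b(\phi),&\psi(\tau)=0.\end{cases}
\]
The fraction lies in $\cO$.

\begin{lemma}\label{local}
At an active $\gp\in S$, a local cocycle $a$ modulo $\pi^j$ lifts to an $\cO$-valued local cocycle if and only if $\rho_\gp(a)=0$.
\end{lemma}
\begin{proof}
Local cocycles factor through the maximal pro-$\ell$ quotient of the decomposition group. This is generated by $\phi$ and $\tau$, with $\phi\tau\phi^{-1}=\tau^Q$, where $Q\equiv1\pmod\ell$ is the norm of $\gp$.

If $\psi(\tau)\ne0$, the relation gives $(1-\Psi(\tau))a(\phi)+\Psi(\phi)a(\tau)=a(\tau)$. If $\psi(\tau)=0$, it gives $(\Psi(\phi)-Q)a(\tau)=0$, and $\Psi(\phi)\ne Q$ since $\Psi(\phi)^{2\ell}=Q^\ell$. Thus $\rho_\gp$ kills all $\cO$-valued cocycles. Conversely, suppose that $\rho_\gp(a)=0$. In the first case $a=a(\tau)(\Psi-1)/(\Psi(\tau)-1)$, and in the second $a$ is unramified. In both cases it lifts.
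\end{proof}

We write $\rho(a)=(\rho_\gp(a))_\gp$, and call $a$ a \emph{Selmer cocycle} if $\rho(a)=0$. A \emph{cocycle of level $k$} is a cocycle $\tilde a$ modulo $\pi^{k+1}$ with $\rho(\tilde a)\equiv0\pmod{\pi^k}$.

\begin{lemma}\label{matrix}
Every Selmer cocycle modulo $\pi^j$ lifts to a cocycle modulo $\pi^{j+1}$.

Moreover, let $J\subset G_R$ be such that evaluation $Z^1(G_S,\fl(\kb))\to\fl^J$ is bijective. Let $M$ be a matrix over $\cO/\pi^{k+1}$ such that $\rho(a)=M\cdot a|_J$ for all cocycles $a$ modulo $\pi^j$ with $j\le k+1$. Then, for $0\le j\le k$, evaluation on $J$ maps the cocycles of level $j$ onto
\[
\{w\in(\cO/\pi^{j+1})^J:\ Mw\equiv0\bmod\pi^j\}.
\]
\end{lemma}
\begin{proof}
The obstruction to lifting lies in $H^2(G_S,\fl(\kb))$, and it is locally trivial on $S$ by Lemma \ref{local}. The module $\fl(\kb)$ is its own Tate dual. By Poitou--Tate duality \cite[(8.6.7)]{NSW}, the group of such classes is dual to the group of classes in $H^1(G_S,\fl(\kb))$ which are locally trivial on $S$. A class of the latter kind restricts to an unramified character of $G_{R'}$ which vanishes on our basis of $\Pic(R')/\ell$. Since $\ell\nmid[R':R]$, the class is zero. This proves the first claim.

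For the second claim we use induction on $j$, the case $j=0$ being the hypothesis on $J$. Given $w$, its reduction modulo $\pi^j$ comes from a cocycle, which is Selmer because $Mw\equiv0$. We lift this cocycle, and correct its values on $J$ by adding $\pi^j$ times a cocycle modulo $\pi$.
\end{proof}

\subsection{The pairings}
For $k\ge1$, let $V_k$ be the space of reductions modulo $\pi$ of Selmer cocycles modulo $\pi^k$, or equivalently of cocycles of level $k$. The space $V_1$ contains a distinguished line $V^0$, spanned by $\psi^\sharp$ if $\kb=1$ and by the coboundary $\kb-1$ otherwise.

For $\tilde a$ of level $k$ and $b\in V_1$, define
\begin{equation}\label{pairing}
[\tilde a,b]=\sum_{\gp\in S\text{ active}}\beta_\gp(b)\,\pi^{-k}\rho_\gp(\tilde a)\in\fl.
\end{equation}
Locally, $\tilde a$ is the sum of a liftable cocycle and $\pi^ka_\gp$, for some character $a_\gp$. The term at $\gp$ then equals the symbol $(a_\gp,b)_\gp$. In particular, it does not depend on the choice of $\phi_\gp$, $\tau_\gp$ or the decomposition group.

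Let $W_k$ be the space of $b\in V_1$ such that $[\tilde a,b]=0$ for all $\tilde a$ of level $k-1$. Reciprocity gives $W_1=V_1$. If $a'$ has level $k-1$, then $\pi a'$ has level $k$ and $[\pi a',b]=[a',b]$. Two cocycles of level $k$ with the same reduction differ by such a $\pi a'$. Hence $W_{k+1}\subset W_k$, and \eqref{pairing} induces a pairing
\[
\langle\ ,\ \rangle_k:V_k\times W_k\to\fl.
\]
Its right kernel is $W_{k+1}$, and its left kernel contains $V_{k+1}$. By induction, $\dim W_k\ge\dim V_k$.

If $d=3$, we call a cocycle $a$ modulo $\pi$ \emph{pure of type $\nu$}, for $\nu:\Delta\to\{\pm1\}$, if $a(\delta g\delta^{-1})=\nu(\delta)a(g)$ for all $g\in G_E$ and $\delta\in G_F$. The possible types are $\kb$ and $\kb\chi$, where $\chi$ is the sign character of $R/F$. The character $\psi$ has type $\chi$ in the same sense. If $d=4$, we call every cocycle modulo $\pi$ pure, and there is a single type, shared by $\psi$.

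\begin{lemma}\label{zero}
If $\zeta_{K_\psi}(1/2)=0$, then for every $k$ there are pure $a\in V_k$ and $b\in W_k$ which are linearly independent modulo $V^0$.
\end{lemma}
\begin{proof}
Let $\bar C_K$ and $\bar C_R$ be the curves of $K_\psi$ and $R$ over $\bar{\mathbb F}_q$. By assumption, $\sqrt q$ is an eigenvalue of the geometric Frobenius on $H^1(\bar C_K,\bar{\mathbb Q}_\ell)$. By Weil, Frobenius is semisimple and is a symplectic similitude with multiplier $q$. The eigenspace is therefore symplectic, and so has dimension at least $2$.

Now $H^1(\bar C_K,\bar{\mathbb Q}_\ell)$ is the first cohomology on $\bar C_R$ of the middle extension of $\omega^\psi$, and it embeds in $H^1(\bar C_R\setminus S,\omega^\psi)$. After twisting by $\kappa$, the eigenspace becomes Frobenius-invariant. The Hochschild--Serre sequence shows that $H^1(G_S,\bar{\mathbb Q}_\ell(\Psi))$ has dimension at least $2$. Including coboundaries, the $\cO$-valued cocycles thus have rank at least $3$. They are Selmer, and one of them reduces to zero only if it is $\pi$ times another. Hence $\dim W_k\ge\dim V_k\ge3$.

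It remains to see that $V_k$ and $W_k$ are spanned by pure elements when $d=3$. Put $(\iota a)(g)=\overline{a(\sigma g\sigma^{-1})}$, where the bar sends $\omega$ to $\omega^{-1}$. This map preserves cocycles and their levels, and $[\iota\tilde a,\iota b]=\pm[\tilde a,b]$. So it preserves $V_k$ and $W_k$. Finally, $a\pm\iota a$ is pure.
\end{proof}

\section{The first Selmer space}\label{first}
In this section and the next, we fix a regular cell and let $x$ be a uniformly random point of it. We assume that some simply ramified prime of $R$ does not divide $f_\psi$. This condition is constant on the cell, and it says that $K_\psi$ has a simply ramified prime. For a cocycle $a$ modulo $\pi$, we write $a_{i,e}=a(\tau_{x_i,e})$.

\begin{prop}\label{typical}
With probability $1-O(e^{-t})$, we have $\dim V_1\ll t$ and the following holds. For any pure $a,b\in V_1$ which are independent modulo $V^0$, the vector $(a_{i,e},b_{i,e})_{0\le e\le d-3}$ takes each value in $\fl^{2(d-2)}$ for at least $k_0$ indices $i$.
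\end{prop}
\begin{proof}
Let $\mathcal Z$ be the group of characters of $G_{R'}$ which ramify only above $S_0$ and above the common prime factors of $f_\psi$ and $\Disc(R)$. By (b), $\#\mathcal Z=e^{O(t)}$. Every character of $G_{R'}$ can be written as
\begin{equation}\label{expand}
a=a_0+\sum_\gP a(\tau_\gP)\eta_\gP,\qquad a_0\in\mathcal Z,
\end{equation}
where $\gP$ runs over the remaining places. For a pure cocycle, this sum is determined by the type and the \emph{ramification vector} $\alpha=(a(\tau_\gq))_{\gq\in\cQ}$.

\emph{Step 1: independence of characters.} For $d=3$, put $\eta_\gq^\nu(g)=\sum_{\delta\in\Delta}\nu(\delta)\eta_\gq(\delta g\delta^{-1})$. Evaluating on inertia groups shows that these characters are linearly independent on $G_H$, as $\gq\in\cQ$ and $\nu$ vary.

For $d=4$, put $\eta^\nu_\gq=\eta_\gq$. We claim that if $a$ and $b$ are characters of $G_S$ with $a(g)+b(\sigma g\sigma^{-1})=0$ on $G_H$, then both are unramified on $\cQ$. Indeed, let $g$ generate inertia at a prime $P$ below $\cQ$, so that $g\in G_H$. The values $a(\delta g\delta^{-1})$ and $b(\delta g\delta^{-1})$ depend only on the coset $G_R\delta$, and they record the ramification at the places above $P$. One of the three cosets corresponds to a place outside $S$, where both values are zero. Since $(G_R\delta,G_R\sigma\delta)$ runs over all ordered pairs of distinct cosets, all the values are zero.

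\emph{Step 2: cocycles unramified at the free primes.} We show that, with probability $1-O(N^{-c})$, no pure $a\in V_1\setminus V^0$ is unramified at all free primes. The candidates for $a$ do not depend on $x$, and the Selmer conditions require that $a(\phi_{x_i,e})=0$ for all $i$ and $e\in\{0,1\}$.

At most $e^{O(t)}\ell^{\#\cQ_{\rm fix}}$ candidates ramify on $\cQ_{\rm fix}$. By Step 1 and Lemma \ref{cheb}, each satisfies the conditions with probability $\ll\ell^{-\#\cQ_{\rm free}}$. This suffices, by (a). There are $e^{O(t)}$ other candidates. Those which are non-zero on $G_H$ satisfy the conditions with probability $\ll\ell^{-r}$. Those which vanish on $G_H$ but not on $G_E$ are excluded by (c).

Finally, suppose that $a\neq0$ vanishes on $G_E$. For $d=3$, it is a coboundary and lies in $V^0$. For $d=4$, it is the character of $E/R$. But that character ramifies above every simply ramified prime of $R$, and hence at a place outside $S$.

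\emph{Step 3: a first moment.} Consider $s\in\{1,2\}$ pairs, each consisting of a type and a vector in $\fl^\cQ$, and adjoin the pair belonging to $\psi$. We call the pairs \emph{independent} if, for each type, the vectors of that type have linearly independent restrictions to $\cQ_{\rm free}$. Outside the exceptional event of Step 2, pure elements of $V_1$ which are independent modulo $V^0$ give independent pairs. We claim that $s$ given independent pairs come from elements of $V_1$ with probability at most
\begin{equation}\label{moment}
e^{O(t)}\ell^{-s\#\cQ}.
\end{equation}

Choose a set $I$ of three indices such that independence already holds on the set $\cQ_I$ of places in $\cQ$ above the $P_i$ with $i\in I$. Condition on the $x_i$ with $i\notin I$. At the cost of a factor $e^{O(t)}$, we may prescribe the components in $\mathcal Z$ of the $s$ cocycles and of $\psi^\sharp$. Let $a$ be one of these $s+1$ characters, with type $\nu$ and vector $\alpha$. By \eqref{expand} and \eqref{symm},
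\[
a(\phi_\gq)=\text{constant}+\sum_{\gp\in\cQ_I}\alpha_\gp\,\eta^\nu_\gq(\phi_\gp)\qquad(\gq\in\cQ\setminus\cQ_I).
\]
By Step 1 and Lemma \ref{cheb}, the joint distribution of the symbols $\eta_\gq^\nu(\phi_\gp)$ is uniform up to a factor $1+o(1)$. By the choice of $I$, the same is true of all the right-hand sides together. The Selmer condition at $\gq$ is $a(\phi_\gq)\psi(\tau_\gq)=\alpha_\gq\psi^\sharp(\phi_\gq)$, so it prescribes one of these values for each cocycle. This proves \eqref{moment}.

Summing \eqref{moment} with $s=1$, we find that the expected number of pure elements of $V_1$, outside the exceptional event of Step 2, is $e^{O(t)}$. Markov's inequality gives the bound for $\dim V_1$. Next take $s=2$. The proportion of pairs of vectors for which some value occurs fewer than $k_0$ times is $\ll r^{k_0}(15/16)^{r-k_0}\ll N^{-c}$. Summing \eqref{moment} over these pairs completes the proof.
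\end{proof}

\section{The higher pairings}\label{higher}
Let $1\le k\le k_0$. A \emph{switch} of level $k$ at $x$ is a triple $(a,b,\mathbf i)$, where $a\in V_k$, $b\in W_k$, and $\mathbf i=(i_0,\dots,i_{k+1})$ is a tuple of distinct indices such that
\begin{equation}\label{switch}
\begin{gathered}
b_{i_1,e}=\dots=b_{i_{k+1},e}=0\quad\text{and}\quad a_{i_2,e}=0\qquad(e=0,1),\\
c(a,b,\mathbf i):=b_{i_0,0}\,a_{i_1,0}+(-1)^k\,b_{i_0,1}\,a_{i_1,1}\ne0.
\end{gathered}
\end{equation}
Let $\mathcal E_k$ be the event that a switch of level $k$ exists.

\begin{prop}\label{drop}
We have $\PP(\mathcal E_k)\le2\,\PP(V_{k+1}\ne V_k)+B^{-1/6}$.
\end{prop}

Let $\mathcal W(x)$ be the set of switches of level $k$. For each tuple $\mathbf i$, put
\[
\Phi_{\mathbf i}(x)=\frac1{\#\mathcal W(x)}\sum_{(a,b):\,(a,b,\mathbf i)\in\mathcal W(x)}\Big(\mathbf 1_{\langle a,b\rangle_k=0}-\frac1\ell\Big)\in[-1,1],
\]
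with $\Phi_{\mathbf i}=0$ outside $\mathcal E_k$. If $V_{k+1}=V_k$, then the pairing vanishes identically. Hence
\[
\sum_{\mathbf i}\Phi_{\mathbf i}\ge\tfrac12\mathbf 1_{\mathcal E_k}-\mathbf 1_{V_{k+1}\ne V_k}.
\]
There are at most $r^{k+2}=B^{o(1)}$ tuples. It is therefore enough to prove that
\begin{equation}\label{goal}
\EE\,\Phi_{\mathbf i}\le2B^{-1/5}
\end{equation}
for each $\mathbf i$. This occupies the rest of the section.

\subsection{Grids}
Fix the coordinates of $x$ outside $\mathbf i$. For $1\le j\le k+1$, choose a \emph{pool} $Y_j$ of $B$ independent uniform elements of $\cX_{i_j}$. Outside an event of probability $1/B$, all pool elements lie above distinct primes. We fix such pools, and put $Y=\prod_jY_j$.

For $z\in Y$ and $y\in\cX_{i_0}$, we write $(z,y)$ for the resulting point of the cell and $S(z,y)$ for its set $S$. We call $y$ \emph{bad} if
\[
\sum_{z\in Y}\Phi_{\mathbf i}(z,y)>B^{k+1-1/5}.
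\]
Then \eqref{goal} follows once we show that the proportion of bad $y$ is at most $2/B$.

Let $\Sigma$ be the union over $z$ of the sets $S(z,y)$, with the two places above $y$ removed. Let $S_1\subset\Sigma$ consist of the places which do not belong to pool elements. Neither set depends on $y$. Choose $J_1\subset G_R$ such that evaluation $Z^1(G_{S_1},\fl(\kb))\to\fl^{J_1}$ is bijective, so that $\#J_1\ll\lambda$.

Adding an active place $\gp$ to a set containing $S_1$ raises the dimension of this space by exactly one. The new cocycle is the $\kb$-component of $\eta_\gP$, for $\gP$ above $\gp$, and it is detected by $\tau_\gp$. So we retain a bijection by adjoining $\tau_\gp$. In this way we obtain sets $J$ for $\Sigma$ and $J(z,y)$ for $S(z,y)$. We also put $J'=J\cup\{\tau_{y,0},\tau_{y,1}\}$.

\subsection{Universal cocycles}
Take a variable $u_p$ for each pool element $p$. Let $\Lambda$ be the quotient of $\cO[(u_p)_p]$ by the elements $(1+u_p)^\ell-1$ and by the $(k+1)$st power of the ideal generated by $\pi$ and the $u_p$. This is a finite local ring with residue field $\fl$. Let $\psi_1$ be the sum of the terms of \eqref{cell} which we have fixed, and define
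\[
\bPsi=\kappa\,\omega^{\psi_1}\prod_p(1+u_p)^{\psi_p}:G_\Sigma\to\Lambda^\times.
\]

Suppose that the values of a $\bPsi$-cocycle generate a finite $\Lambda$-module. Then its values on $J$ already generate that module. Otherwise, a quotient $\fl$ would carry a non-zero cocycle vanishing on $J$. These modules thus have order at most $(\#\Lambda)^{\#J}$, and we choose such a cocycle $\partial:G_\Sigma\to\mathcal D$ with $\#\mathcal D$ maximal. Pairing $\partial$ with any other cocycle shows that it is universal: every $\bPsi$-cocycle in a finite $\Lambda$-module is a $\Lambda$-linear image of $\partial$.

Given $y$, we make the same construction with one more variable $u$, the character $\bPsi\cdot(1+u)^{\psi_y}$, and the two places above $y$ added to $\Sigma$. This gives a ring $\Lambda'$ and a universal cocycle $\partial'$, whose module is generated by $\partial'(J')$. Modulo $u$, $\partial'\tau_{y,0}$ and $\partial'\tau_{y,1}$, the cocycle $\partial'$ becomes a $\bPsi$-cocycle of $G_\Sigma$. Consequently, any relation $\partial g=\sum_{j\in J}c_{g,j}\,\partial j$ lifts to a relation
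\begin{equation}\label{lift}
\partial'g=\sum_{j\in J'}(c_{g,j}+c'_{g,j})\,\partial'j,\qquad\text{with }c'_{g,j}\in u\Lambda'\text{ for }j\in J,
\end{equation}
where we put $c_{g,j}=0$ for $j\notin J$.

For $z\in Y$, let $\mathrm{sp}_z:\Lambda'\to\cO/\pi^{k+1}$ send $u,u_{z_1},\dots,u_{z_{k+1}}$ to $\pi$, and the other variables to $0$. It takes the universal character to the character $\Psi$ of the point $(z,y)$. Every cocycle $a$ at that point, modulo $\pi^{k+1}$ or a lower power, therefore satisfies
\begin{equation}\label{special}
a(g)=\sum_{j\in J(z,y)}\mathrm{sp}_z(c_{g,j}+c'_{g,j})\,a(j).
\end{equation}
Here we used that $a$ vanishes on the inertia groups of the unused pool elements.

We call the $\phi_\gp$ and $\tau_\gp$, for the active places in $\Sigma$ and the two places above $y$, the \emph{test elements}. Above a marked prime $p$ we take these to be $\phi_{p,e}$ and $\tau_{p,e}$. Applying \eqref{special} to the test elements expresses both $\rho$ and $\beta$ in terms of values on $J(z,y)$. In particular, it gives a matrix $M(z,y)$ to which Lemma \ref{matrix} applies.

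\subsection{Commutators}
Let $\Omega/E$ be the compositum of $H$ and the fields cut out by $g\mapsto(\bPsi,\partial)(\sigma^eg\sigma^{-e})$ on $G_E$, for $e=0,1$. It is a Galois $\ell$-extension which does not depend on $y$, and
\[
\log[\Omega:F]\le B^{O(k_0)}=\exp\big(O(\lambda^{11/30})\big)\le D^{1/2}.
\]
Its ramified primes have total degree $O(N^{3/2})$. So Lemma \ref{cheb} applies to $\cX_{i_0}$, and it gives a coset $C$ of $\Gamma$. Call an element of $C$ bad if it is a Frobenius element of a bad $y$. It suffices to show that the proportion of bad elements is at most $1/B$.

For $z\in Y$, let
\[
\gamma_z=[\tau_{z_{k+1}},[\dots,[\tau_{z_2},\tau_{z_1}]\dots]],\qquad\text{where }[g,g']=gg'g^{-1}g'^{-1}.
\]
This is a commutator in $G_E$, so its image lies in $\Gamma$. The cocycle identity gives
\[
\partial[g,g']=(\bPsi(g)-1)\partial g'-(\bPsi(g')-1)\partial g.
\]
By \eqref{marking}, we have $\bPsi(\tau_{p,0})=1+u_p$ and $\bPsi(\tau_{p,1})=(1+u_p)^{-1}$. As monomials of degree $k+1$ vanish in $\Lambda$, we find for $e=0,1$ that
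\begin{equation}\label{comm}
\partial(\sigma^e\gamma_z\sigma^{-e})=(-1)^{ek}\,u_{z_3}\cdots u_{z_{k+1}}\big(u_{z_2}\,\partial\tau_{z_1,e}-u_{z_1}\,\partial\tau_{z_2,e}\big).
\end{equation}

Fix $\phi_*\in G_E$ with image in $C$. For $\xi\in\{0,\dots,\ell-1\}^Y$, put $\phi_\xi=\big(\prod_z\gamma_z^{\xi_z}\big)\phi_*$, with the product taken in a fixed order. For each $\xi$, the map $\phi_*\mapsto\phi_\xi$ permutes $C$. We have thus reduced the problem to showing that $\phi_\xi$ is bad for a proportion at most $1/B$ of all $\xi$.

For every $\xi$ with $\phi_\xi$ bad, choose a corresponding bad $y=y_\xi$. After conjugating $\phi_y$ and $\tau_y$ in $G_E$, we may assume that $\phi_y=\phi_\xi$ on $\Omega$. This affects neither the switches nor the pairings. For the test elements $g$ belonging to $\Sigma$, we fix the coefficients $c_{g,j}$ once and for all. For $g=\tau_{y,e}$, we take them to be zero. For $g=\phi_{y,e}$, we take those given by
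\begin{equation}\label{frob}
\partial\phi_{y,e}=\partial(\sigma^e\phi_*\sigma^{-e})+\sum_{z\in Y}\xi_z\,\partial(\sigma^e\gamma_z\sigma^{-e}),
\end{equation}
using a fixed expression for the first term and \eqref{comm} for the others. Finally, we choose any lifts \eqref{lift}.

\subsection{Signatures}
We have no control over the coefficients $c'_{g,j}$, but few of their terms matter. Represent each $c'_{g,j}$ by a polynomial of degree at most $k$ over $\cO/\pi^{k+1}$, divisible by $u$ if $j\in J$. A term of $c'_{g,j}$ \emph{involves} a pool element $p$ if its monomial contains $u_p$, or if $g$ or $j$ is one of the elements $\phi_{p,e},\tau_{p,e}$. A term contributes at the point $(z,y)$ only if every pool element it involves is a coordinate of $z$.

Suppose that a term involves $k+1$ pool elements. If $j\in J$, then the monomial contains $u$, so it accounts for at most $k-1$ of them, and $j$ accounts for at most one. If $j\notin J$, then the monomial accounts for at most $k$ of them, and $j$ for none. In both cases,
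\begin{equation}\label{full}
\text{the monomial has degree exactly $k$, and $g$ belongs to a pool element.}
\end{equation}

The \emph{signature} of $\xi$ consists of the values of $\psi_y$ on the test elements, together with the coefficients of all terms involving at most $k$ pool elements. There are at most $((k+1)B+1)^k$ sets of at most $k$ pool elements. For each set, there are $O(\lambda^2)$ choices of $(g,j)$ and at most $(k+1)^{k+1}$ monomials. Each coefficient takes $\ell^{k+1}$ values. Since $k_0\log\lambda=o(\log B)$, the number of signatures is at most
\begin{equation}\label{entropy}
\exp\big(B^{k+1/2}\big).
\end{equation}

\begin{lemma}\label{key}
For each signature $\mathfrak s$ and each $z\in Y$, there is a function $\Phi_{\mathfrak s,z}:\fl\to[-1,1]$ of mean zero such that $\Phi_{\mathbf i}(z,y_\xi)=\Phi_{\mathfrak s,z}(\xi_z)$ whenever $\xi$ has signature $\mathfrak s$.
\end{lemma}
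\begin{proof}
Fix $z$, and let $\xi$ vary with signature $\mathfrak s$. The values of $\Psi$ on the test elements are constant, since $\bPsi$ kills commutators. Hence so are the fractions in the definition of $\rho$. The coefficients in \eqref{special} can vary in only two ways.

First, there are the terms involving $k+1$ pool elements. By \eqref{full}, they change $M(z,y)$ by multiples of $\pi^k$, and only in the rows belonging to $z_1,\dots,z_{k+1}$.

Second, there is the sum in \eqref{frob}. Each term of \eqref{comm} involves all $k+1$ coordinates of its grid point, so only the summand indexed by our $z$ survives in \eqref{special}. It adds the linear form
\[
\xi_z(-1)^{ek}\pi^k\big(a(\tau_{z_1,e})-a(\tau_{z_2,e})\big)
\]
to the row of $M(z,y)$ belonging to $\phi_{y,e}$.

In particular, $\beta$ and the reduction of $M(z,y)$ modulo $\pi^k$ are constant. By Lemma \ref{matrix} and \eqref{pairing}, these data determine $V_k$ and $W_k$ as spaces of vectors indexed by $J(z,y)$. The values $a_{i,e}$ are given by \eqref{special} modulo $\pi$. So the set of all switches is constant, in these coordinates.

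Let $(a,b,\mathbf i)$ be a switch. Choose a lift $w$ of $a|_{J(z,y)}$ with $M(z,y)w\equiv0\pmod{\pi^k}$, independently of $\xi$. Then
\[
\langle a,b\rangle_k=\beta(b)\cdot\pi^{-k}M(z,y)w.
\]
By \eqref{switch}, $\beta(b)$ vanishes on the rows belonging to $z_1,\dots,z_{k+1}$, so the first kind of variation has no effect. The second kind contributes $c(a,b,\mathbf i)\xi_z$. Thus $\langle a,b\rangle_k$ is the value at $\xi_z$ of a non-constant affine function on $\fl$, which has exactly one zero. Substituting these functions into the definition of $\Phi_{\mathbf i}$ gives $\Phi_{\mathfrak s,z}$.
\end{proof}

For a fixed signature $\mathfrak s$ and a uniformly random $\xi$, Hoeffding's inequality gives
\[
\PP\Big(\sum_{z\in Y}\Phi_{\mathfrak s,z}(\xi_z)>B^{k+1-1/5}\Big)\le\exp\big(-\tfrac12B^{k+3/5}\big).
\]
By Lemma \ref{key}, every $\xi$ with $\phi_\xi$ bad lies in one of these events. In view of \eqref{entropy}, the proportion of such $\xi$ is at most $\exp(B^{k+1/2}-\frac12B^{k+3/5})\le1/B$. This proves \eqref{goal}, and with it Proposition \ref{drop}.

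\section{Proofs of the non-vanishing theorems}
\subsection{A single resolvent}
We now prove Theorem \ref{fibre}. By Lemma \ref{regular}, it suffices to work on a regular cell whose fields have a simply ramified prime.

Suppose that $\zeta_{K_\psi}(1/2)=0$ and that the conclusion of Proposition \ref{typical} holds. Lemma \ref{zero} gives pure $a\in V_{k_0}$ and $b\in W_{k_0}$, independent modulo $V^0$. Let $k\le k_0$. If $d=4$, we choose $i_0$ with $(b_{i_0,0},b_{i_0,1})=(1,0)$. We choose $i_1$ at which $a$ has coordinates $(1,0)$ and $b$ has coordinates $(0,0)$, and $k$ further indices at which all coordinates vanish. This gives a switch of level $k$.

If $d=3$, we have $a_{i,1}=\epsilon a_{i,0}$ and $b_{i,1}=\epsilon'b_{i,0}$, with signs $\epsilon,\epsilon'$ independent of $i$. The same choice of the coordinates with $e=0$ gives $c(a,b,\mathbf i)=1+(-1)^k\epsilon\epsilon'$. This is non-zero for all $k$ of one parity.

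In both cases, $\mathcal E_k$ holds for at least $\lfloor k_0/2\rfloor$ values of $k\le k_0$. On the other hand, $V_{k+1}\ne V_k$ for at most $\dim V_1$ values of $k$. Propositions \ref{typical} and \ref{drop} now give
\[
\lfloor k_0/2\rfloor\,\PP\big(\zeta_{K_\psi}(1/2)=0\big)\le\sum_{k\le k_0}\PP(\mathcal E_k)+O(k_0e^{-t})\le2\,\EE\min(k_0,\dim V_1)+O(1)\ll t.
\]
Since $t/k_0\ll\lambda^{-1/7}$, Theorem \ref{fibre} follows. \qed

\subsection{Summing over resolvents}\label{sumsect}
It remains to deduce Theorems \ref{cubic} and \ref{quartic}. For large even $m$, the number of $S_3$-cubic fields with discriminant of degree $m$ is $\asymp q^m$, by Datskovsky--Wright \cite{DW}; see also \cite{Ahl}. The same holds for $S_4$-quartic fields, by Bhargava--Shankar--Wang \cite{BSW}, and it is elementary for quadratic fields. As $\Disc(K_b)=\Disc(R)$ for non-zero $b\in\cU_R$, we obtain
\begin{equation}\label{average}
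\sum_{\deg\Disc(R)=m}\#\cU_R\ll q^m.
\end{equation}
If $R'=R$, then $\ell^{h(R)}=\ell\,\#\cU_R$. Otherwise, for non-constant $R$, we have $\ell^{h(R)}=\ell\,\#\cU_R\,\#\cU_{R^*}$, where $R^*$ is the constant quadratic twist of $R$. Hence only $O(q^m\ell^{-h/2})$ of these resolvents have $h(R)>h$.

Write $X=q^n$ and $N=n-m$. Call $R$ \emph{good} if it has a simply ramified prime, $N\ge n^{2/3}$, and $h(R)\le(\log N)^{1/42}$. Theorem \ref{fibre} applies to every good $R$. A resolvent without a simply ramified prime is either constant quadratic, or cubic with constant quadratic resolvent, and by Lemma \ref{count}(i) there are $O(q^{m/2})$ of these. So Lemma \ref{count}(ii) shows that the good resolvents contribute
\begin{equation}\label{main}
\gg nq^n(\log n)^{-O(1)}
\end{equation}
fields to $\mathcal F_d(X)$. There are three kinds of fields which Theorem \ref{fibre} does not cover.

First, by Lemma \ref{count}(i) and \eqref{average}, the resolvents with $N<n^{2/3}$ contribute $\ll n^{2/3}q^n(\log n)^{O(1)}$ fields.

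Second, consider the resolvents which fail only the condition on $h(R)$. By Lemma \ref{count} and \eqref{average}, they contribute
\[
\ll nq^n(\log n)^{O(1)}\exp\big(-c(\log n)^{1/42}\big)+q^n.
\]

Third, there are the fields $K$ without a simply ramified prime. For $d=3$, their resolvent is the constant quadratic extension, and there are $O(q^n)$ of them. For $d=4$, let $\mathfrak d_R$ be the discriminant of the quadratic resolvent of $R$. These fields have $\mathfrak d_R\mid f_K$, and $\theta(\mathfrak d_R)=1$, so their number is
\[
\ll q^n(\log n)^{O(1)}\sum_R\frac{\#\cU_R}{|\Disc(R)|\,|\mathfrak d_R|}.
\]
This sum converges. The terms with $\deg\mathfrak d_R>m/8$ are handled by \eqref{average}. For the others, the cubic cases of Lemma \ref{count}(i) and \eqref{average} show that there are $O(mq^{5m/8})$ such $R$ for each $m$. Each of them has $\#\cU_R\le2^{2g_R}\le2^m\le q^{m/4}$, where $g_R$ is the genus, because $q\ge17$.

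All three contributions are smaller than \eqref{main} by more than any power of $\log n$. As $\log N\asymp\log\log X$ for good $R$, Theorems \ref{cubic} and \ref{quartic} follow from Theorem \ref{fibre}. \qed

\begin{thebibliography}{99}
\bibitem{Ahl} V. Ahlquist, \emph{Averages of Artin characters and their relation to the Davenport--Heilbronn theorem}, arXiv:2610.01837.
\bibitem{BSW} M. Bhargava, A. Shankar and X. Wang, \emph{Geometry-of-numbers methods over global fields I: Prehomogeneous vector spaces}, arXiv:1512.03035.
\bibitem{BF} H. M. Bui and A. Florea, \emph{Zeros of quadratic Dirichlet $L$-functions in the hyperelliptic ensemble}, Trans. Amer. Math. Soc. \textbf{370} (2018).
\bibitem{CT1} H. Cohen and F. Thorne, \emph{Dirichlet series associated to cubic fields with given quadratic resolvent}, Michigan Math. J. \textbf{63} (2014).
\bibitem{CT2} H. Cohen and F. Thorne, \emph{Dirichlet series associated to quartic fields with given cubic resolvent}, Res. Number Theory \textbf{2} (2016).
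\bibitem{DW} B. Datskovsky and D. J. Wright, \emph{Density of discriminants of cubic extensions}, J. Reine Angew. Math. \textbf{386} (1988).
\bibitem{ELS} J. S. Ellenberg, W. Li and M. Shusterman, \emph{Nonvanishing of hyperelliptic zeta functions over finite fields}, Algebra Number Theory \textbf{14} (2020).
\bibitem{FJ} M. D. Fried and M. Jarden, \emph{Field arithmetic}, 3rd ed., Springer, 2008.
\bibitem{KPS} P. Koymans, C. Pagano and M. Shusterman, \emph{Chowla's non-vanishing conjecture over $\fq(T)$}, arXiv:2609.11855.
\bibitem{Mor} M. Morishita, \emph{Knots and primes}, Springer, 2012.
\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem{SST} A. Shankar, A. S\"odergren and N. Templier, \emph{Central values of zeta functions of non-Galois cubic fields}, arXiv:2107.10900.
\bibitem{ST} A. Shankar and F. Thorne, \emph{On the asymptotics of cubic fields ordered by general invariants}, arXiv:2207.06514.
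\bibitem{Shen} J. Shen, \emph{Chowla's nonvanishing conjecture over global function fields of odd characteristic}, arXiv:2612.34089.
\bibitem{Smith1} A. Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.
\bibitem{Smith2} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.
\bibitem{Sound} K. Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=1/2$}, Ann. of Math. \textbf{152} (2000).
\bibitem{Wood} M. M. Wood, \emph{On the probabilities of local behaviors in abelian field extensions}, Compos. Math. \textbf{146} (2010).
\end{thebibliography}

\end{document}
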